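\documentclass[twoside,12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\w}{W^{1,p}_0(\Omega)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Gaps in the spectrum of the $p$-Laplace operator]{Gaps in the spectrum of the $p$-Laplace operator on planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $1<p<\infty$ and every bounded planar domain, finitely connected if $p<2$, the Dirichlet spectrum of the $p$-Laplace operator is shown to have measure zero in a right neighborhood of the second eigenvalue. In particular, it is never equal to $\{\lambda_1\}\cup[\lambda_2,+\infty[$. The proof rests on a compactness theorem and a Morse index estimate for the degenerate linearized problem.
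\end{abstract}
\maketitle

\section{Introduction}
In 1987, Garc\'ia Azorero and Peral~\cite{GP} used minimax methods to produce a diverging sequence of eigenvalues of the problem
\begin{equation}\label{eq:eig}
\begin{cases}
-\dvg\left(|\nabla u|^{p-2}\nabla u\right)=\lambda|u|^{p-2}u&\text{in }\Omega\,,\\
u=0&\text{on }\partial\Omega\,,
\end{cases}
\end{equation}
where $\Omega$ is a bounded connected open subset of $\R^N$ and $1<p<\infty$. The set $\sigma(-\Delta_p)$ of all the eigenvalues is closed. Its minimum $\lambda_1$ is simple and isolated~\cite{An,Li}, and its next element $\lambda_2$ has a minimax characterization~\cite{AT,DR,BF}.

Minimax methods, however, cannot show that a number larger than $\lambda_2$ is \emph{not} an eigenvalue. This is the information needed for nonlinear problems. The nonresonance condition $\lambda\notin\sigma(-\Delta_p)$ is the basic assumption of the nonlinear Fredholm alternative~\cite{FNSS} and of the Amann--Zehnder type theorems in~\cite{CD} and~\cite[Theorem~1.1]{CDV}. Cingolani, Degiovanni and Vannella~\cite{CDV} pointed out that even the extreme case
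\begin{equation}\label{eq:half}
\sigma(-\Delta_p)=\{\lambda_1\}\cup[\lambda_2,+\infty[
\end{equation}
had not been ruled out. If it occurred, those results would be empty above $\lambda_2$.

Recently, eigenvalues which are not of minimax type have been found by Bobkov~\cite{Bo} and by Fern\'andez Bonder and Pinasco~\cite{FP}. The only progress on~\eqref{eq:half} that we know of for $N\geq2$ is due to Fern\'andez Bonder, Pinasco and Salort~\cite{FPS}. They consider convex or $C^{1,\alpha}$ domains and $p$ in a neighborhood of $2$ which depends on $\Omega$ and is not explicit. There they exclude~\eqref{eq:half}, by comparison with the Laplace operator. They also prove that, for $p$ close to $2$, the spectrum below a fixed level has measure zero, if the eigenvalues of $-\Delta$ below that level have multiplicity at most three. For a prescribed $p\neq2$, to our knowledge, no number larger than $\lambda_2$ was known to lie outside the spectrum, even for a disc or a square.

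Here we settle the question in the plane, for every $p$. We assume that:
\begin{itemize}
\item[$(\Omega)$] $\Omega$ is a bounded connected open subset of $\R^2$ and, if $1<p<2$, the set $\R^2\setminus\Omega$ has finitely many connected components.
\end{itemize}
No regularity of $\partial\Omega$ is required. Every bounded Lipschitz domain satisfies~$(\Omega)$.

\begin{thm}\label{thm:main}
Let $1<p<\infty$ and assume $(\Omega)$. Then there exists $\delta>0$ such that the compact set
\[
\sigma(-\Delta_p)\cap[\lambda_2,\lambda_2+\delta]
\]
has Lebesgue measure zero. In particular, every right neighborhood of $\lambda_2$ contains an open interval free of eigenvalues, and~\eqref{eq:half} is false.
\end{thm}

This follows from a more precise statement: near a second eigenfunction, three scalar parameters determine an eigenfunction, and they control its eigenvalue quadratically.

\begin{thm}\label{thm:jet}
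Let $1<p<\infty$, assume $(\Omega)$ and let $u$ be an eigenfunction for $\lambda_2$. Then there exist $x_0\in\Omega$ with $u(x_0)\neq0$, a neighborhood $\mathcal U$ of $u$ in $\w$ and $C>0$ such that
\begin{multline*}
|\mu_1-\mu_2|+\int_\Omega\left(|\nabla u_1|+|\nabla u_2|\right)^{p-2}|\nabla u_1-\nabla u_2|^2\,dx\\
\leq C\left(|u_1(x_0)-u_2(x_0)|^2+|\nabla u_1(x_0)-\nabla u_2(x_0)|^2\right)
\end{multline*}
whenever $u_1,u_2\in\mathcal U$ are eigenfunctions with eigenvalues $\mu_1,\mu_2$.
\end{thm}

Two classical facts lie behind these results. For a linear operator in the plane, the second eigenvalue has multiplicity at most three, by the nodal argument of Cheng~\cite{Ch}. Homogeneity removes one of the three parameters, and in two variables the Morse--Sard theorem needs only $C^{1,1}$ regularity~\cite{Ba}. Results of Sard type for functionals with two dimensional kernels go back to Poho\v zaev~\cite{Po}. For~\eqref{eq:eig} they were introduced in~\cite{FPS}, where normalized differences of eigenfunctions are studied as $p\to2$.

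For fixed $p$, the difficulty is that such differences solve a linear equation whose coefficients behave like $|\nabla u|^{p-2}$ and $|u|^{p-2}$. They could concentrate on the critical set, on the nodal set, or at the boundary. Weighted spaces adapted to this degeneracy have been studied mainly for positive solutions in regular domains~\cite{Ta,DS,BL,CDS}. We prove a compactness theorem for the sign changing eigenfunctions at hand. For $p<2$ it comes from a topological argument, based on the nonplanarity of the graph $K_{3,3}$. For $p>2$ we also need a weighted Bochner type inequality.

\begin{rem}
By Theorem~\ref{thm:main}, in the plane the nonresonance assumption of~\cite[Theorem~1.1]{CDV} holds for all $\lambda$ in an open subset of full measure of $]-\infty,\lambda_2+\delta[$.
\end{rem}

\begin{rem}
The number $\delta$ is obtained by compactness. We do not prove that $\lambda_2$ is isolated, and we make no claim on the spectrum above $\lambda_2+\delta$ or on the case $N\geq3$. There the kernel of the linearized problem may be larger, and a quadratic estimate no longer implies a Sard property~\cite{Wh}.
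\end{rem}

Section~\ref{sect:lin} collects the statements on the linearized problem. They are proved in Section~\ref{sect:prooflin}, after the preparation made in Sections~\ref{sect:aux}--\ref{sect:deg}. Theorems~\ref{thm:main} and~\ref{thm:jet} are deduced in Section~\ref{sect:proofs}.

\section{The linearized problem}\label{sect:lin}
From now on we assume $(\Omega)$ and $p\neq2$, the case $p=2$ being classical. If $p<2$, filling an isolated point of $\R^2\setminus\Omega$ does not change $\w$. Thus we may suppose that none of the components $K_1,\dots,K_\ell$ of $\R^2\setminus\Omega$ is a point. If $p>2$, we set $\ell=0$. Functions in $\w$ are extended by zero, and integrals are over $\Omega$ unless otherwise stated.

Let $\Psi(\xi)=|\xi|^p/p$ and
\[
f(v)=\frac1p\int|\nabla v|^p-\frac{\lambda_2}p\int|v|^p\,.
\]
For $\delta\geq0$, let $E_\delta$ be the set of the eigenfunctions $u$ with eigenvalue in $[\lambda_2,\lambda_2+\delta]$ and $1/2\leq\|u\|_p\leq2$. They are of class $C^1$ in $\Omega$, and we write
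\[
\Gamma_u=\{x\in\Omega:\,u(x)=0\}\,,\qquad Z_u=\{x\in\Omega:\,\nabla u(x)=0\}\,.
\]

\begin{thm}\label{thm:nodal}
If $\delta>0$ is small enough and $u\in E_\delta$, then $\Gamma_u\cap Z_u=\emptyset$, both sets have measure zero, and $|u|^{p-2}\in L^q_{loc}(\Omega)$ for some $q>1$.

If $u\in E_0$, then $\Gamma_u$ is contained in a single component of $\Omega\setminus Z_u$.
\end{thm}

Given $u,u'\in E_\delta$, set $u^t=u+t(u'-u)$ and
\begin{gather*}
A_{u,u'}=\int_0^1\Psi''(\nabla u^t)\,dt\,,\qquad b_{u,u'}=(p-1)\int_0^1|u^t|^{p-2}\,dt\,,\\
\|v\|_{u,u'}^2=\int A_{u,u'}[\nabla v]^2+\int b_{u,u'}v^2\,.
\end{gather*}
Up to constants depending only on $p$, the eigenvalues of the matrix $A_{u,u'}$ are comparable with $(|\nabla u|+|\nabla u'|)^{p-2}$, and $b_{u,u'}$ is comparable with $(|u|+|u'|)^{p-2}$. When $u'=u$ we write $A_u$, $b_u$ and $\|~\|_u$.

If $p<2$, let $X_u$ be the space of the $v\in\w$ with $\|v\|_u<\infty$. If $p>2$, let $X_u$ be the space of the $v\in W^{1,1}_{loc}(\Omega)$ which are limits in $\|~\|_u$ of functions in $C^\infty_c(\Omega)$. On $X_u$ we consider the quadratic form
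\[
Q_u(v)=\int A_u[\nabla v]^2-\lambda_2\int b_uv^2\,,
\]
and we denote by $Q_u(\cdot,\cdot)$ the associated bilinear form.

\begin{thm}\label{thm:compact}
Let $\delta>0$ be small enough and let $u_n,u_n'\in E_\delta$ both converge to $u$ in $\w$. Let $v_n\in\w$ be such that $\|v_n\|_{u_n,u'_n}$ is bounded.

Then, up to a subsequence, $(v_n)$ converges to some $v\in X_u$ a.e. and weakly in $W^{1,2}_{loc}(\Omega\setminus Z_u)$. Moreover,
\[
b_{u_n,u_n'}^{1/2}\,v_n\to b_u^{1/2}\,v\quad\text{in }L^2(\Omega)\,,\qquad
\int A_u[\nabla v]^2\leq\liminf_n\int A_{u_n,u'_n}[\nabla v_n]^2\,.
\]
\end{thm}

The last result of this section bounds the Morse index of a second eigenfunction.

\begin{thm}\label{thm:index}
Let $u\in E_0$. Then:
\begin{itemize}
\item[$(a)$] $Q_u$ is not negative definite on any two dimensional subspace of $X_u$;
\item[$(b)$] if $v\in X_u\setminus\{0\}$ vanishes in a neighborhood of $\Gamma_u$, then $Q_u(v)>0$.
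\end{itemize}
\end{thm}

\section{Some auxiliary results}\label{sect:aux}
We will use the following known facts. Here $B_r=B_r(0)$.
\begin{itemize}
\item[$(F_1)$] If $U$ and $\Delta_pU$ are bounded, then $U$ satisfies interior $C^{1,\beta}$ estimates~\cite{DB,To}, and $|\nabla U|^{p-2}\nabla U\in W^{1,2}_{loc}$~\cite{CM}.
\item[$(F_2)$] Let $0<\kappa<1$ and let $O\subseteq B_1$ be an open set which contains no circle $\partial B_r$ with $\kappa\leq r<1$. If $U\in W^{1,p}(O)$ is bounded, vanishes on $\partial O\cap B_1$ and satisfies $|\Delta_pU|\leq\mu$ in $O$, then
\[
\sup_{O\cap B_\kappa}|U|\leq C\Bigl(\kappa^\beta\sup_O|U|+\mu^{1/(p-1)}\Bigr)\,,
\]
where $C,\beta>0$ depend only on $p$. This is the usual capacitary boundary estimate~\cite[Chapter~4]{MZ}. It applies because, in the plane, a closed set meeting all circles with radius in $[r,2r]$ has $p$-capacity at least $c\,r^{2-p}$.
\item[$(F_3)$] A nonconstant $p$-harmonic function $U$ in a planar domain is not constant on any disc. Near a critical point $z_0$ it has the form $U(z_0)+\operatorname{Re}\chi^k$, where $k\geq2$ and $\chi$ is a local homeomorphism with $\chi(z_0)=0$. Indeed, the representation with $k\geq1$ follows from~\cite{AL}, and the index $1-k$ of $\nabla U$ at $z_0$ is negative because $\partial_zU$ is quasiregular~\cite{Ma}.
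\item[$(F_4)$] Eigenfunctions with $\lambda>\lambda_1$ change sign. The number $\lambda_2$ is the infimum of $\max_{S^1}\|\nabla\gamma\|_p^p$ over the odd continuous maps $\gamma$ from $S^1$ into $\{v\in\w:\|v\|_p=1\}$ (see~\cite{BF} for arbitrary domains).
\end{itemize}
It is standard that $E_\delta$ is compact in $\w$ and bounded in $L^\infty(\Omega)$. It is also equicontinuous on $\R^2$, by Morrey's inequality if $p>2$ and by $(F_1)$, $(F_2)$ if $p<2$. Hence convergence in $E_\delta$ implies uniform convergence and convergence in $C^1_{loc}(\Omega)$. By Schauder estimates, it implies smooth convergence away from $\Gamma_u\cup Z_u$, where $u$ is the limit.

\begin{lem}\label{lem:disjoint}
Consider nonnegative functions $\phi_i\in\w\setminus\{0\}$ with $f(\phi_i)\leq0$ and $\phi_i\phi_j=0$ for $i\neq j$.
\begin{itemize}
\item[$(a)$] Given two such functions, we have $f(\phi_1)=f(\phi_2)=0$, and $\phi_1-c\phi_2$ is an eigenfunction for $\lambda_2$ for some $c>0$.
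\item[$(b)$] There cannot be three such functions. In particular, each $u\in E_0$ has exactly two nodal domains.
\end{itemize}
\end{lem}
\begin{proof}
The unit sphere of $L^p$ meets the span of $\phi_1,\phi_2$ in an odd loop on which $\|\nabla v\|_p^p\leq\lambda_2$. This loop contains an eigenfunction for $\lambda_2$. Otherwise an odd deformation would push it below that level, against $(F_4)$. The eigenfunction changes sign, so it is a multiple of $\phi_1-c\phi_2$ with $c>0$. Testing its equation with $\phi_i$, we get $f(\phi_i)=0$.

For $(b)$ we argue in the spirit of~\cite{CFG}. By $(a)$, there would be eigenfunctions $\phi_1-c\phi_2$ and $\phi_1-c'\phi_3$. Take a disc in $\{\phi_1>0\}$ whose closure lies in $\Omega$ and contains a zero $x$ of $\phi_1$. The two eigenfunctions have the same gradient at $x$, which is not zero by Hopf's lemma~\cite{Va}. So they are both negative on some open set, against $\phi_2\phi_3=0$.
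\end{proof}

We need a version of the two nodal domain property which is stable and holds at all small levels.

\begin{prop}\label{prop:levels}
There exist $\delta,t_0>0$ and $L\geq2$ with the following property. For $u\in E_\delta$ and $0<t\leq t_0$, let $P_t^\pm$ be the closure of the component of $\{\pm u>t\}$ which contains a given maximum point of $\pm u$. Then $\max(\pm u)\geq Lt_0$ and
\[
|u|<Lt\qquad\text{outside }P_t:=P_t^+\cup P_t^-\,.
\]
\end{prop}
\begin{proof}
We show that, for suitable $\delta$ and $L$, at most two components of $\{|u|>t\}$ meet $\{|u|\geq Lt\}$, for any $t>0$. Then $t_0$ is chosen by the compactness of $E_\delta$.

Otherwise there are $u_n\in E_{1/n}$, with eigenvalues $\mu_n$, numbers $t_n>0$ and three components $D$ of $\{|u_n|>t_n\}$ with $\sup_D|u_n|\geq nt_n$. For each of them set $\phi=(|u_n|-t_n)1_D/\sup_D|u_n|$. Testing the equation, we find
\[
\int|\nabla\phi|^p\leq\mu_n\int\Bigl(\phi+\frac1n\Bigr)^{p-1}\phi\,,\qquad
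\int|\nabla(\phi-k)^+|^p\leq\mu_n\int(\phi-k)^+
\]
for all $k\geq0$. By Stampacchia's lemma, the second inequality gives
\[
1-\frac1n\leq\max\phi\leq\frac14+C\,|\{\phi>1/4\}|^{\frac{p}{2(p-1)}}\,.
\]
Hence $\|\phi\|_p$ is bounded away from zero. The weak limits of the three sequences contradict Lemma~\ref{lem:disjoint}$(b)$.
\end{proof}

Until Section~\ref{sect:proofs}, the numbers $\delta$, $t_0$ and $L$ are those of Proposition~\ref{prop:levels}.

The next lemma is the form of the Morse--Sard theorem that we will use (compare~\cite{Ba}).

\begin{lem}\label{lem:sard}
Let $S\subseteq\R^2$ be bounded and let $h:S\to\R$ satisfy $|h(\xi)-h(\xi')|\leq C|\xi-\xi'|^2$. Then $h(S)$ has measure zero.
\end{lem}
\begin{proof}
We may assume that $S$ is compact. Since $h$ maps null sets to null sets, it suffices to consider the set $S'$ of the density points of $S$. Let $\xi\in S'$ and let $k\geq1$ be an integer. If $\xi'\in S$ is close enough to $\xi$, each point $\xi+j(\xi'-\xi)/k$, $0\leq j\leq k$, is within $|\xi'-\xi|/k$ of $S$. Summing along the resulting chain, we get $|h(\xi')-h(\xi)|\leq9C|\xi'-\xi|^2/k$.

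By Vitali's lemma, there are disjoint discs $B_{r_j}(\xi_j)$, with $r_j\leq1$, such that the discs $B_{5r_j}(\xi_j)$ cover $S'$ and the oscillation of $h$ on each of them is at most $C'r_j^2/k$. The sum of the $r_j^2$ is bounded independently of $k$, and we let $k\to\infty$.
\end{proof}

\section{A planarity argument}\label{sect:planar}
We will use the following property of the plane.
\begin{itemize}
\item[$(P)$] Let $X,Y$ be disjoint closed connected sets. Let $\alpha_1,\alpha_2,\alpha_3$ be disjoint arcs from $X$ to $Y$, which meet $X\cup Y$ only at their endpoints. Then there is no point, outside these five sets, from which each $\alpha_i$ can be reached by a path avoiding $X$, $Y$ and the other two arcs.
\end{itemize}
Otherwise, after slightly thickening $X$ and $Y$, one could draw a planar graph having $K_{3,3}$ as a minor.

\begin{lem}\label{lem:discs}
There exist $\kappa\in\,]0,1/4[$ and $s_0>0$ with the following property. Let $u\in E_\delta$, $0<t\leq t_0$ and $0<s\leq s_0$. Let $D_i=B_s(a_i)$ be finitely many disjoint discs, contained in $\Omega$ if $p>2$, such that:
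\begin{itemize}
\item[$(i)$] each $B_{\kappa s}(a_i)$ meets $P_t\cup(\R^2\setminus\Omega)$;
\item[$(ii)$] there are paths $\gamma_i$ in $\Omega\cap\{|u|\leq t/2\}$, from a common point outside the discs to points $z_i\in B_{\kappa s}(a_i)$, with $\gamma_i\cap D_j=\emptyset$ for $j\neq i$.
\end{itemize}
Then the component of $\Omega\cap D_i$ containing $z_i$ meets $P_t$ for at most $n_0:=(\ell+1)(\ell+2)$ indices $i$.
\end{lem}
\begin{proof}
Call \emph{walls} the $\ell+2$ sets $P_t^+,P_t^-,K_1,\dots,K_\ell$. They are closed, connected and pairwise disjoint. By equicontinuity, their diameters exceed $2s_0$ if $s_0$ is small. Let $O_i$ be the component containing $z_i$ of the complement of the walls in $D_i$.

Let $i$ be an index for which the component in the statement meets $P_t$. Then $\partial O_i\cap D_i$ meets $P_t$, say $P_t^+$. Suppose that it meets no other wall. Then $U(z)=u(a_i+sz)/t-1$ satisfies the assumptions of $(F_2)$ on the rescaled set $O_i$, by $(i)$, with
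\[
|U|\leq L+1\,,\qquad \mu=(\lambda_2+\delta)L^{p-1}s^p\,.
\]
If $\kappa$ and $s_0$ are small, we get $|u(z_i)/t-1|<1/2$, against $(ii)$.

Thus $\partial O_i\cap D_i$ meets two walls. The points which are accessible from $O_i$ are dense in $\partial O_i$. So these walls are joined by an arc $\alpha_i\subseteq D_i$ whose interior lies in $O_i$. We can continue $\gamma_i$ inside $O_i$ until it reaches $\alpha_i$. There are $n_0/2$ pairs of walls. If there were more than $n_0$ such indices, three of them would share the same pair, against $(P)$.
\end{proof}

The discs and the paths will be provided by the next lemma.

\begin{lem}\label{lem:arms}
Let $m\geq1$. Let $S_n\subseteq\R^2\setminus B_1$ be closed sets which meet $\overline{B_2}$ and whose components have diameter at least $1$. Then, up to a subsequence, there exist:
\begin{itemize}
\item a connected open set $O$ with $B_1\subseteq O\subseteq B_3$, each compact subset of which is eventually disjoint from $S_n$;
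\item disjoint discs $B_s(a_i)\subseteq B_3\setminus\{0\}$, $1\leq i\leq m$, with $\dist(a_i,S_n)\to0$;
\item paths $\gamma_i$ in $O$ from $0$ to points $z_i\in B_{\kappa s}(a_i)$, with $\gamma_i\cap B_s(a_j)=\emptyset$ for $j\neq i$.
\end{itemize}
\end{lem}
\begin{proof}
We may assume that $S_n\to S$ in the sense of Kuratowski. The set $S$ meets every small circle centered at one of its points, so it has no isolated points. Let $O$ be the component of $B_3\setminus S$ containing $B_1$. Then $\partial O\cap B_3$ is a nonempty subset of $S$ without isolated points. Hence it contains $m$ distinct points $a_i$ which are accessible from $O$. Join $0$ to $a_i$ by a path in $O\cup\{a_i\}$, choose $s$ small, and stop each path shortly before its end.
\end{proof}

Unique continuation for~\eqref{eq:eig} in the plane has been proved by Mercuri~\cite{Me} with quasiconformal methods, and nodal and singular sets are estimated in~\cite{LWY}. We need bounds which do not deteriorate near the boundary.

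\begin{prop}\label{prop:doubling}
There exist $r_0,C>0$ such that, if $u\in E_\delta$, $r\leq r_0$ and $B_{3r}(x)\subseteq\Omega$, then
\begin{gather}
\sup_{B_{2r}(x)}|u|\leq C\sup_{B_r(x)}|u|\,,\label{eq:doubling}\\
0<\sup_{B_r(x)}|u|\leq C\inf_{B_r(x)}\left(|u|+r|\nabla u|\right)\,.\label{eq:trans}
\end{gather}
\end{prop}
\begin{proof}
If~\eqref{eq:doubling} fails, there are $u_n$, $x_n$ and $r_n\to0$ with
\[
M_n:=\sup_{B_{2r_n}(x_n)}|u_n|>n\sup_{B_{r_n}(x_n)}|u_n|\,.
\]
By equicontinuity $M_n\to0$. Let $t_n=M_n/L$ and $U_n(z)=u_n(x_n+r_nz)/t_n$. Lemma~\ref{lem:arms} applies, with $m=n_0+1$, to the sets $S_n=(P_{t_n}-x_n)/r_n$. On compact subsets of $O$ we eventually have $|U_n|<L$. So a subsequence converges locally uniformly in $O$ to a $p$-harmonic function. This function vanishes in $B_1$, hence in $O$ by $(F_3)$. Therefore $|U_n|\leq1/2$ on the paths $\gamma_i$ for large $n$. Scaling back, we get $n_0+1$ discs in $\Omega$ which satisfy the assumptions of Lemma~\ref{lem:discs} and all meet $P_{t_n}$, a contradiction.

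By~\eqref{eq:doubling} and connectedness, $u$ cannot vanish on a disc. Suppose that the second inequality in~\eqref{eq:trans} fails along $u_n$, $x_n$ and $r_n\to0$, with constants tending to infinity. Set now $M_n=\sup_{B_{r_n}(x_n)}|u_n|$. Again $M_n\to0$. By~\eqref{eq:doubling}, a subsequence of $U_n(z)=u_n(x_n+r_nz)/M_n$ converges in $C^1_{loc}(B_2)$ to a $p$-harmonic function $U\not\equiv0$. At some $z_0\in\overline{B_1}$ we have $U(z_0)=0$ and $\nabla U(z_0)=0$.

By $(F_3)$, $U=\operatorname{Re}\chi^k$ with $k\geq2$ on a closed neighborhood $V=\{|\chi|\leq\tau\}$ of $z_0$. Let $t_n=\tau^kM_n/(2L)$, and let $X,Y$ be the rescaled sets $P^+_{t_n},P^-_{t_n}$. For large $n$ we have $X\cap V\subseteq\{U>0\}$ and $Y\cap V\subseteq\{U<0\}$. Moreover, the $2k$ points of $\partial V$ where $U=\pm\tau^k$ lie alternately in the interior of $X$ and of $Y$. Hence $\partial V$ contains $2k\geq4$ disjoint arcs from $X$ to $Y$, which meet $X\cup Y$ only at their endpoints. Each of them contains a zero of $U$, and is reached from $z_0$ along a branch of $\{U=0\}$. This contradicts $(P)$.
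\end{proof}

By~\eqref{eq:trans}, we have $\Gamma_u\cap Z_u=\emptyset$, so that $\Gamma_u$ has measure zero. By $(F_1)$, the divergence of $|\nabla u|^{p-2}\nabla u$ vanishes a.e. on $Z_u$. Since $u\neq0$ there, $Z_u$ also has measure zero.

\section{The singular case}\label{sect:sing}
In this section $1<p<2$. Given $u,u'\in E_\delta$ and a disc $B$, set
\[
M(B)=\sup_B|u|+\sup_B|u'|\,.
\]
Fix $q>1$ with $q(2-p)<1$. If $B=B_r(x)$ is as in Proposition~\ref{prop:doubling}, we have
\begin{equation}\label{eq:local}
A_{u,u'}\geq c\Bigl(\frac{M(B)}r\Bigr)^{p-2}\ \text{in }B\,,\qquad
\Bigl(\frac1{|B|}\int_Bb_{u,u'}^q\Bigr)^{1/q}\leq CM(B)^{p-2}\,.
\end{equation}
The first inequality follows from~\eqref{eq:doubling} and $(F_1)$. For the second one, suppose that $\sup_B|u|\geq\sup_B|u'|$. The function $U(z)=u(x+rz)/\sup_B|u|$ is bounded in $C^{1,\beta}(B_{3/2})$ and satisfies $|U|+|\nabla U|\geq c$ in $B_1$. Hence $|B_1\cap\{|U|<\tau\}|\leq C\tau$ for all $\tau>0$, and $|U|^{q(p-2)}$ has a bounded integral over $B_1$.

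Let $d(x)=\dist(x,\partial\Omega)$.

\begin{lem}\label{lem:mean}
There exist $r_1\in\,]0,r_0]$ and $C>0$ such that, if $u,u'\in E_\delta$, $x\in\Omega$, $d=d(x)\leq r_1$ and $B=B_{d/4}(x)$, then
\[
\Bigl(\frac1{|B|}\int_B|v|\Bigr)^2\leq C\Bigl(\frac{M(B)}d\Bigr)^{2-p}\int_{\Omega\cap B_{3d}(x)}A_{u,u'}[\nabla v]^2
\]
for every $v\in\w$.
\end{lem}
\begin{proof}
It suffices to show that, given $u_n,u_n',x_n$ with $d_n=d(x_n)\to0$, the inequality holds with a fixed constant along a subsequence. Let $B^n=B_{d_n/4}(x_n)$ and $\Omega_n=(\Omega-x_n)/d_n$. Let $U_n(z)=u_n(x_n+d_nz)/M(B^n)$, and define $U_n'$ in the same way. Apply Lemma~\ref{lem:arms} to $S_n=\R^2\setminus\Omega_n$, with $m=2n_0+1$.

Using~\eqref{eq:doubling} along chains of discs, we see that $U_n$ and $U'_n$ are bounded on compact subsets of $O$. In particular, $|U_n|,|U_n'|\leq T/2$ on the paths $\gamma_i$, for some $T$. Since $M(B^n)\to0$, Lemma~\ref{lem:discs} applies to both $u_n$ and $u_n'$ with $t=TM(B^n)$. So there is an index $i$, constant along a subsequence, such that
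\[
|U_n|+|U'_n|\leq2LT\qquad\text{in }O_n\,,
\]
where $O_n$ is the component of $\Omega_n\cap B_s(a_i)$ containing $z_i$.

Let $O_n'=O_n\cap B_{s/2}(a_i)$. Test the equation of $U_n$ with $\eta^pU_n1_{O_n}$, where $\eta\in C^\infty_c(B_s(a_i))$ is a cutoff function, and do the same for $U_n'$. We find that $\nabla U_n$ and $\nabla U_n'$ are bounded in $L^p(O_n')$. They are also bounded on a fixed smooth connected open set $D\Subset O$ containing $B_{1/4}$ and $z_i$.

If $v\in C^\infty_c(\Omega_n)$, then $v1_{O_n}$ is smooth in $B_s(a_i)$. For large $n$, it vanishes somewhere on each circle $\partial B_r(a_i)$ with $s/4\leq r\leq s/2$. Poincar\'e's inequality gives $\|v\|_{L^p(O_n')}\leq C\|\nabla v\|_{L^p(O'_n)}$, and this extends to $v\in W^{1,p}_0(\Omega_n)$. The set $D\cap O'_n$ contains a fixed disc around $z_i$. By Poincar\'e's inequality in $D$ and H\"older's inequality,
\[
\|v\|_{L^1(B_{1/4})}^2\leq C\|\nabla v\|^2_{L^p(D\cup O'_n)}\leq C\int_{D\cup O_n'}\left(|\nabla U_n|+|\nabla U_n'|\right)^{p-2}|\nabla v|^2\,.
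\]
Scaling back, we obtain the assertion.
\end{proof}

\begin{prop}\label{prop:hardy}
There exists $C>0$ such that, for $u,u'\in E_\delta$, $0<\eps\leq r_1$ and $v\in\w$,
\[
\int_{\Omega\cap\{d<\eps\}}b_{u,u'}v^2\leq C\eps^p\int A_{u,u'}[\nabla v]^2\,.
\]
\end{prop}
\begin{proof}
Let $B$ be as in Lemma~\ref{lem:mean}. By that lemma, \eqref{eq:local} and the inequalities of H\"older and Sobolev,
\begin{align*}
\int_Bb_{u,u'}v^2&\leq Cd^2M(B)^{p-2}\Bigl[\int_B|\nabla v|^2+\Bigl(\frac1{|B|}\int_B|v|\Bigr)^2\Bigr]\\
&\leq Cd^p\int_{\Omega\cap B_{3d}(x)}A_{u,u'}[\nabla v]^2\,.
\end{align*}
For each $j\geq0$, cover $\Omega\cap\{2^{-j-1}\eps\leq d<2^{-j}\eps\}$ with such discs, so that the enlarged discs have bounded overlap. Then sum over the discs and over $j$.
\end{proof}

\section{The degenerate case}\label{sect:deg}
In this section $p>2$. Let $u\in E_\delta$ have eigenvalue $\lambda$. All the constants are independent of $u$. Set
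\[
\varrho=|\nabla u|\,,\qquad F=\varrho^{p-2}\nabla u\,,\qquad g=\lambda|u|^{p-2}u=-\dvg F\,.
\]
Ara\'ujo, Teixeira and Urbano~\cite{ATU} proved that, in the plane and for $p>2$, bounded functions with bounded $p$-Laplacian satisfy interior $C^{1,1/(p-1)}$ estimates. It follows that $F$ is locally Lipschitz in $\Omega$. Indeed, let $x\notin Z_u$ vary in a compact subset of $\Omega$, and let $r=c\varrho(x)^{p-1}$ with $c$ small. Then $|\nabla u-\nabla u(x)|\leq\varrho(x)/2$ in $B_r(x)$. Schauder estimates for $(u(x+rz)-u(x))/(r\varrho(x))$ give $|D^2u(x)|\leq C\varrho(x)^{2-p}$, that is, $|DF(x)|\leq C$. Finally, $F$ is continuous and vanishes on $Z_u$.

Integrating by parts, for every Lipschitz field $\Phi$ with compact support in $\Omega$ we obtain
\begin{equation}\label{eq:bochner}
\int\tr(DF\,D\Phi)=\int\dvg F\,\dvg\Phi=\int\nabla g\cdot\Phi\,.
\end{equation}
At a point outside $Z_u$, let $(h_{ij})$ be the matrix of $D^2u$ in an orthonormal frame whose first vector is $\nabla u/\varrho$. Then
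\begin{equation}\label{eq:DF}
DF=\varrho^{p-2}\begin{pmatrix}(p-1)h_{11}&(p-1)h_{12}\\h_{12}&h_{22}\end{pmatrix},\qquad
\tr(DF\,DF)\geq c|DF|^2\geq c'g^2\,.
\end{equation}
The next estimate is a scale invariant form of a result of Damascelli and Sciunzi~\cite{DS}.

\begin{lem}\label{lem:A2}
Let $K\subseteq\Omega$ be compact. For $x\in K$, $r$ small and $t>0$, we have
\begin{equation}\label{eq:small}
|B_r(x)\cap\{|F|<t\}|\leq C_K\,t\,r\,.
\end{equation}
Consequently:
\begin{itemize}
\item[$(a)$] $\varrho^{2-p}$ is bounded in $L^q(K)$ for some $q>1$;
\item[$(b)$] $u(Z_u)$ has measure zero;
\item[$(c)$] if $v\in W^{1,1}(\Omega)$ has compact support and $\|v\|_u<\infty$, its mollifications converge to $v$ in $\|~\|_u$.
\end{itemize}
\end{lem}
\begin{proof}
By~\eqref{eq:trans} and the compactness of $E_\delta$, for small $r$ either $|F|\geq c_K$ in $B_{2r}(x)$, or $|g|\geq c_K$ there. In the first case~\eqref{eq:small} is obvious. In the second case take $\Phi=\eta F/\max\{|F|,t\}$ in~\eqref{eq:bochner}, where $\eta$ is a cutoff function between $B_r(x)$ and $B_{2r}(x)$. Since
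\[
\tr\bigl(DF\,D(F/|F|)\bigr)=\varrho^{p-3}\bigl((p-1)h_{12}^2+h_{22}^2\bigr)\geq0\,,
\]
from~\eqref{eq:DF} we get
\[
\frac{c'}t\int_{\{|F|<t\}}\eta g^2\leq\int\bigl(|DF||\nabla\eta|+\eta|\nabla g|\bigr)\leq C_Kr\,.
\]
This proves~\eqref{eq:small}.

We have $\varrho^{p-2}=|F|^\vartheta$ with $\vartheta=(p-2)/(p-1)<1$, whence $(a)$. By~\eqref{eq:small} and the Lipschitz continuity of $F$, the set $Z_u\cap K$ is covered by $O(1/t)$ discs of radius $t$ centered on it. On each of them the oscillation of $u$ is $o(t)$, whence $(b)$.

If $|F|\geq r$ in $B_r(x)$, the values of $|F|$ in this disc are comparable. Otherwise $|F|\leq Cr$ there, and by~\eqref{eq:small} the mean of $|F|^{-\vartheta}$ is at most $Cr^{-\vartheta}$. Thus $\varrho^{p-2}$ satisfies Muckenhoupt's $A_2$ condition on small discs. By the Cauchy--Schwarz inequality, mollification is then uniformly bounded in $L^2(\varrho^{p-2}dx)$ on functions supported in $K$. Since $b_u$ is bounded and $v\in L^2(\Omega)$, $(c)$ follows.
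\end{proof}

For $0<\eps\leq1$, set
\[
m_\eps=\max\{\varrho,\eps|u|\}>0\,,\qquad G_\eps=m_\eps^{-p/2}|F|\,,\qquad H_\eps=m_\eps^{-p/2}|DF|\,,
\]
and write $G=G_1$, $H=H_1$. We have $|\nabla m_\eps|/m_\eps\leq|DF|/|F|$ where $\varrho>\eps|u|$, and $|\nabla m_\eps|/m_\eps\leq1$ a.e. elsewhere. Hence
\begin{equation}\label{eq:G}
G_\eps^2\leq\varrho^{p-2}\,,\qquad G_\eps\leq\eps^{-p/2}G\,,\qquad|\nabla G|\leq C(H+G)\,.
\end{equation}
The next proof exploits a sign which is favorable because $p$ exceeds the dimension. For $p$-harmonic functions this phenomenon is known, see~\cite{Sa}.

\begin{prop}\label{prop:bochner}
For every $v\in\w$ we have $Gv\in W^{1,2}_0(\Omega)$ and
\begin{equation}\label{eq:Gv}
\int|\nabla(Gv)|^2+\int H^2v^2\leq C\int\varrho^{p-2}|\nabla v|^2+C\int G^2v^2\,.
\end{equation}
Moreover, for every $\tau>0$ there exist $C_\tau$ and a compact set $K\subseteq\Omega$, independent of $u$ and $v$, such that
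\begin{equation}\label{eq:ehrling}
\int\bigl(G^2+|u|^{p-2}\bigr)v^2\leq\tau\int\varrho^{p-2}|\nabla v|^2+C_\tau\int_Kv^2\,.
\end{equation}
\end{prop}
\begin{proof}
By density and Fatou's lemma, we may assume that $v\in C^\infty_c(\Omega)$. We claim that, with $c>0$ independent of $\eps$,
\[
T:=\tr\bigl(DF\,D(m_\eps^{-p}F)\bigr)\geq cH_\eps^2-C_\eps G_\eps^2\qquad\text{a.e. in }\Omega\,.
\]
Where $\varrho\leq\eps|u|$, \eqref{eq:DF} gives $T\geq cH_\eps^2-pH_\eps G_\eps$, and we use Young's inequality. Where $\varrho>\eps|u|$, we have $m_\eps^{-p}F=\nabla u/\varrho^2$ and
\[
T=\varrho^{p-4}\bigl(h_{22}^2+(p-2)h_{12}^2-(p-1)h_{11}^2\bigr)\,.
\]
There the equation gives $|h_{22}+(p-1)h_{11}|=|g|\varrho^{2-p}\leq C_\eps\varrho$. Since $(p-1)^2>p-1$, we get $T\geq c\varrho^{p-4}|D^2u|^2-C_\eps\varrho^{p-2}$. The claim follows.

Take $\Phi=v^2m_\eps^{-p}F$ in~\eqref{eq:bochner}. Then
\[
\int Tv^2\leq2\int H_\eps G_\eps|v||\nabla v|+C\int|u|^{p-2}\varrho^pm_\eps^{-p}v^2\,.
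\]
By~\eqref{eq:DF} we have $|u|^{2p-2}\leq C|DF|^2$. So Young's inequality gives $|u|^{p-2}\varrho^pm_\eps^{-p}\leq\eta H_\eps^2+C_\eta G_\eps^2$ for any $\eta>0$. Absorbing the terms with $H_\eps$ and using~\eqref{eq:G}, we find
\begin{equation}\label{eq:Heps}
\int H_\eps^2v^2\leq C\int\varrho^{p-2}|\nabla v|^2+C_\eps\int G^2v^2\,,
\end{equation}
with $C$ independent of $\eps$. For $\eps=1$, this and~\eqref{eq:G} yield~\eqref{eq:Gv}.

By the inequalities of H\"older and Sobolev,
\[
\int_{\Omega\setminus K}G^2v^2\leq C|\Omega\setminus K|^{1/2}\int|\nabla(Gv)|^2\,.
\]
Since $G$ is bounded on $K$, \eqref{eq:Gv} gives the part of~\eqref{eq:ehrling} which concerns $G^2$, once $|\Omega\setminus K|$ is small. Finally, considering the two regions separately, we have
\[
|u|^{p-2}\leq C\eps^pH_\eps^2+\eps^{2-p}G_\eps^2\,.
\]
By~\eqref{eq:Heps} it follows that
\[
\int|u|^{p-2}v^2\leq C\eps^p\int\varrho^{p-2}|\nabla v|^2+C_\eps\int G^2v^2\,.
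\]
We choose $\eps$ small and apply the part already proved.
\end{proof}

\begin{lem}\label{lem:density}
Let $v\in W^{1,1}_{loc}(\Omega)$ satisfy $\|v\|_u<\infty$, $Gv\in W^{1,2}_0(\Omega)$ and $Hv\in L^2(\Omega)$. Then $v\in X_u$.
\end{lem}
\begin{proof}
We may assume that $v\geq0$. By Lemma~\ref{lem:A2}$(c)$, it suffices to approximate $v$ by functions with compact support. Let
\[
\chi=\min\bigl\{1,(\varrho/|u|-1)^+\bigr\}\,,
\]
with $\chi=1$ on $\Gamma_u$. This function is locally Lipschitz. On $\{\chi>0\}$ we have $G^2=\varrho^{p-2}$ and $G|\nabla\chi|\leq C(H+G)$. Hence $\chi v$ and $(1-\chi)v$ have finite norm.

The functions $\eta_k=\min\{1,(k|u|-1)^+\}$ have compact support in $\Omega$. On $\{\chi<1\}$ we have $\varrho\leq2|u|$, whence
\[
\varrho^{p-2}|\nabla\eta_k|^2\leq C|u|^{p-2}1_{\{|u|\leq2/k\}}\,.
\]
By dominated convergence, $\eta_k(1-\chi)v\to(1-\chi)v$ in $\|~\|_u$.

Next, take nonnegative $\phi_k\in C^\infty_c(\Omega)$ converging to $Gv$ in $W^{1,2}_0(\Omega)$ and a.e. On $\Omega\setminus Z_u$ let $e_k=(Gv-\phi_k)^+/G$. Then $0\leq e_k\leq v$, $e_k\to0$ a.e., and $\chi(v-e_k)$ has compact support. By~\eqref{eq:G},
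\[
\varrho^{(p-2)/2}|\nabla(\chi e_k)|\leq|\nabla(Gv-\phi_k)|+C(H+G)e_k\,.
\]
Therefore $\|\chi e_k\|_u\to0$, again by dominated convergence.
\end{proof}

\section{Proof of the results of Section~\ref{sect:lin}}\label{sect:prooflin}
\noindent\emph{Proof of Theorem~\ref{thm:nodal}.}
The first part follows from Section~\ref{sect:planar} and, if $p<2$, from~\eqref{eq:local}.

Observe that $u(Z_u)$ has measure zero. For $p>2$ this is Lemma~\ref{lem:A2}$(b)$. For $p<2$, $(F_1)$ gives $u\in C^1\cap W^{2,2}_{loc}$, and the Morse--Sard theorem holds for $W^{2,1}$ functions of two variables~\cite{BKK}.

Now let $u\in E_0$ and $x_1,x_2\in\Gamma_u$. Through $x_j$ draw a short segment $I_j\subseteq\Omega\setminus Z_u$, with endpoints $x_j^\pm\in\{\pm u>0\}$. By Lemma~\ref{lem:disjoint}$(b)$, the points $x_1^\pm$ and $x_2^\pm$ are joined by a path $\gamma^\pm$ in $\{\pm u>0\}$. Choose a regular value $t$ with $0<t<\min_{\gamma^+}u$, and let $D$ be the component of $\{u>t\}$ containing $\gamma^+$. Then $D\Subset\Omega$ is a connected open set of class $C^1$. So the component of $\R^2\setminus\overline D$ containing $\gamma^-$ is bounded by a single Jordan curve. This curve avoids $Z_u$ and meets both $I_1$ and $I_2$. Thus $x_1$ and $x_2$ are in the same component of $\Omega\setminus Z_u$.
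\qed

\bigskip\noindent\emph{Proof of Theorem~\ref{thm:compact}.}
Write $A_n=A_{u_n,u'_n}$ and $b_n=b_{u_n,u'_n}$. The sequence $(\nabla v_n)$ is bounded in $L^2_{loc}(\Omega\setminus Z_u)$. It is also bounded in $L^2_{loc}(\Omega)$ if $p<2$, and in $L^s_{loc}(\Omega)$ for some $s>1$ if $p>2$, by Lemma~\ref{lem:A2}$(a)$. Moreover, $(v_n)$ is bounded in $L^2$ on a closed disc where $u\neq0$. Hence a subsequence converges to some $v\in W^{1,1}_{loc}(\Omega)$ a.e., in $L^2_{loc}(\Omega)$ and weakly in $W^{1,2}_{loc}(\Omega\setminus Z_u)$.

We have $A_n\to A_u$ locally uniformly in $\Omega\setminus Z_u$, and $Z_u$ has measure zero. This gives the lower semicontinuity. Together with Fatou's lemma, it shows that $\|v\|_u<\infty$.

Let $p<2$. By H\"older's inequality $(v_n)$ is bounded in $\w$, so $v\in X_u$. The sequence $(b_n)$ converges a.e. to $b_u$ and, by~\eqref{eq:local}, is bounded in $L^q_{loc}(\Omega)$ with $q>1$. The sequence $(v_n)$ is bounded in $L^s_{loc}(\Omega)$ for every finite $s$. Therefore $b_n^{1/2}v_n\to b_u^{1/2}v$ in $L^2_{loc}(\Omega)$. By Proposition~\ref{prop:hardy}, the convergence holds in $L^2(\Omega)$.

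Let $p>2$, and denote by $G^n,H^n$ the weights $G,H$ associated with $u_n$. They converge to those of $u$ outside $\Gamma_u\cup Z_u$. By Proposition~\ref{prop:bochner}, $(G^nv_n)$ is bounded in $W^{1,2}_0(\Omega)$ and $(H^nv_n)$ is bounded in $L^2(\Omega)$. Hence $Gv\in W^{1,2}_0(\Omega)$ and $Hv\in L^2(\Omega)$. By Lemma~\ref{lem:density}, $v\in X_u$.

Take $\phi\in C^\infty_c(\Omega)$ with $\|v-\phi\|_u\leq1$, and apply~\eqref{eq:ehrling} to $v_n-\phi$, for both $u_n$ and $u_n'$. We get
\[
\limsup_n\int b_n(v_n-\phi)^2\leq C\tau+C_\tau\int_K(v-\phi)^2\leq C\tau+C'_\tau\|v-\phi\|_u^2\,,
\]
where the last step uses the local bounds from the beginning of the proof. Since $b_n^{1/2}\phi\to b_u^{1/2}\phi$ uniformly, the assertion follows by choosing first $\tau$ and then $\phi$.
\qed

\bigskip\noindent\emph{Proof of Theorem~\ref{thm:index}.}
$(a)$ If $f(w)<0$, then exactly one of $f(w^+)$ and $f(w^-)$ is negative, by Lemma~\ref{lem:disjoint}$(a)$. Thus $\{f<0\}$ is the disjoint union of the open sets
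\[
\mathcal N_\pm=\{w\in\w:\,f(w)<0,\ f(w^\pm)<0\}\,.
\]
If $w\leq u$, then $w^+u^-=0$ and $f(u^-)=0$, so the same lemma gives $f(w^+)\geq0$. Hence $w\notin\mathcal N_+$. In the same way, $w\geq u$ implies $w\notin\mathcal N_-$.

Suppose that $Q_u$ is negative definite on a plane $V$. If $p>2$, we may assume that $V\subseteq C^\infty_c(\Omega)$. Take $v\in V\setminus\{0\}$ and let $Y=V+\R|v|\subseteq\w$. We have $Q_u(|v|)=Q_u(v)<0$. The set $\{Q_u<0\}$ is path connected in $Y$, because the negative index is at least two. So it contains a path $\gamma$ from $|v|$ to $-|v|$. As $t\to0$,
\[
f(u+tw)=\frac{t^2}2\,Q_u(w)+o(t^2)\qquad\text{uniformly for }w\in\gamma\,.
\]
For $p>2$ this holds because $f$ is of class $C^2$. For $p<2$ it follows by dominated convergence from
\[
0\leq\Psi(\xi+\zeta)-\Psi(\xi)-\nabla\Psi(\xi)\cdot\zeta\leq C|\xi|^{p-2}|\zeta|^2
\]
and its scalar version, since $Y$ is a finite dimensional subspace of $X_u$. For small $t>0$, the path $u+t\gamma$ then joins $\mathcal N_+$ to $\mathcal N_-$ inside $\{f<0\}$, which is impossible.

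$(b)$ We use Picone's identity. Assume first that $v\in\w$. Let $v_k$ be its truncation at the levels $\pm k$, and let $h=|u|+1/k$. Since $v$ vanishes near $\Gamma_u$, the function $\operatorname{sign}(u)\,v_k^2/h$ belongs to $\w$. Use it to test the equation of $u$, written as $-\dvg(A_u\nabla u)=\lambda_2b_uu$. We get
\[
\int A_u\Bigl[\nabla v_k-\frac{v_k}h\nabla h\Bigr]^2=\int A_u[\nabla v_k]^2-\lambda_2\int b_u\frac{|u|}h\,v_k^2\,.
\]
By Fatou's lemma,
\begin{equation}\label{eq:picone}
\int A_u\Bigl[\nabla v-\frac vu\nabla u\Bigr]^2\leq Q_u(v)\,.
\end{equation}
If $p>2$ and $v\in X_u$, take $\phi_k\in C^\infty_c(\Omega)$ converging to $v$ in $\|~\|_u$ and a.e. The functions $\min\{v^+,\phi_k^+\}-\min\{v^-,\phi_k^-\}$ also converge to $v$, and have compact support in $\Omega\setminus\Gamma_u$. We mollify them by Lemma~\ref{lem:A2}$(c)$, and obtain~\eqref{eq:picone} again by Fatou's lemma.

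If $Q_u(v)\leq0$, then $v/u$ is constant on each nodal domain of $u$. Since $v$ vanishes near $\Gamma_u$, we conclude that $v=0$.
\qed

\section{Proof of the main results}\label{sect:proofs}
\noindent\emph{Proof of Theorem~\ref{thm:jet}.}
We may assume that $\|u\|_p=1$, so that all the eigenfunctions close to $u$ belong to $E_\delta$. By Theorem~\ref{thm:nodal}, $\Gamma_u$ lies in a component $\Omega_0$ of $\Omega\setminus Z_u$. Let $x_0$ be any point of $\Omega_0\setminus\Gamma_u$.

\emph{Step 1.} Let $u_1,u_2$ be eigenfunctions close to $u$ and let $w=u_1-u_2$. For every $\phi\in\w$,
\begin{equation}\label{eq:diff}
\int A_{u_1,u_2}\nabla w\cdot\nabla\phi-\mu_1\int b_{u_1,u_2}w\phi=(\mu_1-\mu_2)\int|u_2|^{p-2}u_2\phi\,.
\end{equation}
The functional $\|\nabla v\|_p^p-\mu_1\|v\|_p^p$ and its derivative vanish at $u_1$, while its value at $u_2$ is $(\mu_2-\mu_1)\|u_2\|_p^p$. By Taylor's formula, applied to the integrands, $|\mu_1-\mu_2|\leq C\|w\|_{u_1,u_2}^2$. Taking $\phi=w$ in~\eqref{eq:diff}, we also get
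\[
\|w\|^2_{u_1,u_2}\leq C\int b_{u_1,u_2}w^2+C|\mu_1-\mu_2|\,\|w\|_p\,.
\]
Since $\|w\|_p$ is small, it follows that
\begin{equation}\label{eq:quad}
|\mu_1-\mu_2|+\|w\|_{u_1,u_2}^2\leq C\int b_{u_1,u_2}w^2\,.
\end{equation}
It remains to bound the last integral by $C(|w(x_0)|^2+|\nabla w(x_0)|^2)$.

\emph{Step 2.} Suppose that no such bound holds. Then there are eigenfunctions $u_n\neq u_n'$ converging to $u$, with eigenvalues $\mu_n,\mu_n'$, such that, setting
\[
\tau_n^2=\int b_{u_n,u_n'}(u_n-u_n')^2\,,\qquad v_n=\frac{u_n-u_n'}{\tau_n}\,,
\]
we have $v_n(x_0)\to0$ and $\nabla v_n(x_0)\to0$. Write $\|~\|_n=\|~\|_{u_n,u_n'}$, and let $Q_n$ be the bilinear form on the left-hand side of~\eqref{eq:diff} for this pair.

We have $\tau_n\to0$. By~\eqref{eq:quad}, $\|v_n\|_n$ is bounded and $(\mu_n-\mu_n')/\tau_n\to0$. By the Cauchy--Schwarz inequality, $\int|u_n'|^{p-1}|\phi|\leq C\|\phi\|_n$. Therefore
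\begin{equation}\label{eq:almost}
|Q_n(v_n,\phi)|\leq o(1)\,\|\phi\|_n\qquad\text{uniformly in }\phi\in\w\,.
\end{equation}
By Theorem~\ref{thm:compact}, a subsequence of $(v_n)$ converges to some $v\in X_u$ with
\[
\int b_uv^2=1\,,\qquad Q_u(v)\leq0\,,
\]
and
\begin{equation}\label{eq:linear}
-\dvg(A_u\nabla v)=\lambda_2b_uv\qquad\text{in }\Omega_0\,.
\end{equation}
In $\Omega_0$ the matrix $A_u$ is continuous and positive definite, and $b_u\in L^q_{loc}$ with $q>1$. For such planar equations the strong unique continuation property holds~\cite{Al}. By Theorem~\ref{thm:index}$(b)$, $v$ does not vanish identically in $\Omega_0$. Hence it has a finite vanishing order at $x_0$.

Near $x_0$ the coefficients of the equations of the $v_n$ converge smoothly, and so does $(v_n)$. Thus $v(x_0)=0$ and $\nabla v(x_0)=0$.

\emph{Step 3.} We adapt Cheng's argument. By the local structure of nodal lines~\cite{Ch}, $x_0$ has a small connected neighborhood $V$ which the zero set of $v$ divides into $2k\geq4$ sectors, with vertex $x_0$ and alternating signs. Let $\eta$ be a cutoff function, equal to $1$ on $V$ and supported where the convergence is smooth. Set
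\[
\tilde v_n=v_n+\eta(v-v_n)\,.
\]
Then $\tilde v_n\in\w$ is continuous, equals $v$ in $V$, and $\|\tilde v_n-v_n\|_n\to0$.

Consider four consecutive sectors. If the first and the third lie in the same nodal domain of $\tilde v_n$, then the second and the fourth do not, by the Jordan curve theorem. So, along a subsequence, three fixed sectors $S_1,S_2,S_3$ lie in distinct nodal domains $D^1_n,D^2_n,D^3_n$ of $\tilde v_n$. Let $w_n^i=\tilde v_n1_{D^i_n}\in\w$. By~\eqref{eq:almost},
\[
Q_n(w^i_n,w^i_n)=Q_n(\tilde v_n,w_n^i)\to0\,.
\]
Theorem~\ref{thm:compact} provides limits $w_1,w_2\in X_u$ with $w_1w_2=0$ a.e. and $Q_u(w_i)\leq0$. In particular, $Q_u(w_1,w_2)=0$. Moreover, $w_i=v$ on $S_i$, and $w_i=0$ on the other two chosen sectors.

The functionals $Q_u(w_1,\cdot)$ and $Q_u(w_2,\cdot)$ are linearly independent on $C^\infty_c(V)$. Indeed, suppose that $c_1w_1+c_2w_2$ solves~\eqref{eq:linear} in $V$. It vanishes on $S_3$, hence in $V$ by unique continuation, so that $c_1=c_2=0$. Thus there are $\psi_1,\psi_2\in C^\infty_c(V)$ with $Q_u(w_i,\psi_j)=-\delta_{ij}$. For $c\in\R^2$ and $\eps>0$,
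\[
Q_u\Bigl(\sum_{i=1}^2c_i(w_i+\eps\psi_i)\Bigr)\leq(-2\eps+C\eps^2)|c|^2\,.
\]
For small $\eps$, this contradicts Theorem~\ref{thm:index}$(a)$.
\qed

\bigskip\noindent\emph{Proof of Theorem~\ref{thm:main}.}
Let $u\in E_0$, and let $x_0$ and $\mathcal U$ be as in Theorem~\ref{thm:jet}, with $\mathcal U$ small. Let $S\subseteq\R^2$ be the bounded set of the vectors $\nabla u_1(x_0)$, where $u_1\in\mathcal U$ is an eigenfunction with $u_1(x_0)=u(x_0)$. By Theorem~\ref{thm:jet}, the eigenvalue of $u_1$ is a function $h$ of $\nabla u_1(x_0)$, and
\[
|h(\xi)-h(\xi')|\leq C|\xi-\xi'|^2\qquad\text{for all }\xi,\xi'\in S\,.
\]
By Lemma~\ref{lem:sard}, $h(S)$ has measure zero.

If an eigenfunction $u_1$ is close enough to $u$, then its multiple $u(x_0)u_1/u_1(x_0)$ belongs to $\mathcal U$ and has the same eigenvalue. Hence $u$ has an open neighborhood $\mathcal V_u$ in $\w$ such that the eigenvalues of the eigenfunctions in $\mathcal V_u$ form a null set.

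Finitely many sets $\mathcal V_u$ cover $E_0$. The compact sets $E_\delta$ decrease to $E_0$ as $\delta\to0$, so the same sets cover $E_\delta$ for some $\delta>0$. For this $\delta$, the set $\sigma(-\Delta_p)\cap[\lambda_2,\lambda_2+\delta]$ has measure zero. Since the spectrum is closed, the remaining assertions follow.
\qed

\begin{thebibliography}{99}
\bibitem{Al} G. Alessandrini, \emph{Strong unique continuation for general elliptic equations in 2D}, J. Math. Anal. Appl. 386 (2012).
\bibitem{An} A. Anane, \emph{Simplicit\'e et isolation de la premi\`ere valeur propre du $p$-laplacien avec poids}, C. R. Acad. Sci. Paris 305 (1987).
\bibitem{AT} A. Anane, N. Tsouli, \emph{On the second eigenvalue of the $p$-Laplacian}, Pitman Res. Notes Math. 343, Longman, 1996.
\bibitem{ATU} D. J. Ara\'ujo, E. V. Teixeira, J. M. Urbano, \emph{A proof of the $C^{p'}$-regularity conjecture in the plane}, Adv. Math. 316 (2017).
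\bibitem{AL} G. Aronsson, P. Lindqvist, \emph{On $p$-harmonic functions in the plane and their stream functions}, J. Differential Equations 74 (1988).
\bibitem{Ba} S. M. Bates, \emph{Toward a precise smoothness hypothesis in Sard's theorem}, Proc. Amer. Math. Soc. 117 (1993).
\bibitem{Bo} V. Bobkov, \emph{Non-Ljusternik--Schnirelman eigenvalues of the pure $p$-Laplacian exist}, arXiv:2604.01138.
\bibitem{BKK} J. Bourgain, M. V. Korobkov, J. Kristensen, \emph{On the Morse--Sard property and level sets of Sobolev and BV functions}, Rev. Mat. Iberoam. 29 (2013).
\bibitem{BF} L. Brasco, G. Franzina, \emph{On the Hong--Krahn--Szego inequality for the $p$-Laplace operator}, Manuscripta Math. 141 (2013).
\bibitem{BL} L. Brasco, E. Lindgren, \emph{Uniqueness of extremals for some sharp Poincar\'e--Sobolev constants}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem{Ch} S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. 51 (1976).
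\bibitem{CM} A. Cianchi, V. Maz'ya, \emph{Second-order two-sided estimates in nonlinear elliptic problems}, Arch. Ration. Mech. Anal. 229 (2018).
\bibitem{CD} S. Cingolani, M. Degiovanni, \emph{Nontrivial solutions for $p$-Laplace equations with right-hand side having $p$-linear growth at infinity}, Comm. Partial Differential Equations 30 (2005).
\bibitem{CDS} S. Cingolani, M. Degiovanni, B. Sciunzi, \emph{Weighted Sobolev spaces and Morse estimates for quasilinear elliptic equations}, J. Funct. Anal. 286 (2024).
\bibitem{CDV} S. Cingolani, M. Degiovanni, G. Vannella, \emph{Amann--Zehnder type results for $p$-Laplace problems}, arXiv:1611.02640.
\bibitem{CFG} M. Cuesta, D. G. de Figueiredo, J.-P. Gossez, \emph{A nodal domain property for the $p$-Laplacian}, C. R. Acad. Sci. Paris 330 (2000).
\bibitem{DS} L. Damascelli, B. Sciunzi, \emph{Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations}, J. Differential Equations 206 (2004).
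\bibitem{DB} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983).
\bibitem{DR} P. Dr\'abek, S. B. Robinson, \emph{Resonance problems for the $p$-Laplacian}, J. Funct. Anal. 169 (1999).
\bibitem{FP} J. Fern\'andez Bonder, J. P. Pinasco, \emph{Non-Ljusternik--Schnirelmann eigenvalues of the Dirichlet $p$-Laplacian for every $p\neq2$}, arXiv:2612.42839.
\bibitem{FPS} J. Fern\'andez Bonder, J. P. Pinasco, A. Salort, \emph{On the spectrum of the Dirichlet $p$-Laplacian}, arXiv:2612.42823.
\bibitem{FNSS} S. Fu\v c\'ik, J. Ne\v cas, J. Sou\v cek, V. Sou\v cek, \emph{Spectral analysis of nonlinear operators}, Lecture Notes in Math. 346, Springer, 1973.
\bibitem{GP} J. P. Garc\'ia Azorero, I. Peral Alonso, \emph{Existence and nonuniqueness for the $p$-Laplacian: nonlinear eigenvalues}, Comm. Partial Differential Equations 12 (1987).
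\bibitem{Li} P. Lindqvist, \emph{On the equation $\dvg(|\nabla u|^{p-2}\nabla u)+\lambda|u|^{p-2}u=0$}, Proc. Amer. Math. Soc. 109 (1990).
\bibitem{LWY} H. Liu, L. Wang, X. Yang, \emph{Sharp bounds on nodal and singular sets of Dirichlet $p$-Laplacian eigenfunctions in planar domains}, arXiv:2612.46344.
\bibitem{MZ} J. Mal\'y, W. P. Ziemer, \emph{Fine regularity of solutions of elliptic partial differential equations}, Amer. Math. Soc., 1997.
\bibitem{Ma} J. J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc. Amer. Math. Soc. 103 (1988).
\bibitem{Me} C. Mercuri, \emph{Unique continuation, nonexistence and bubbling for the critical $p$-Laplace equation II: the degenerate elliptic case and higher dimensions}, arXiv:2611.06694.
\bibitem{Po} S. I. Poho\v zaev, \emph{On the set of critical values of functionals}, Mat. Sb. 75 (1968).
\bibitem{Sa} S. Sarsa, \emph{Note on an elementary inequality and its application to the regularity of $p$-harmonic functions}, Ann. Fenn. Math. 47 (2022).
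\bibitem{Ta} P. Tak\'a\v c, \emph{On the Fredholm alternative for the $p$-Laplacian at the first eigenvalue}, Indiana Univ. Math. J. 51 (2002).
\bibitem{To} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984).
\bibitem{Va} J. L. V\'azquez, \emph{A strong maximum principle for some quasilinear elliptic equations}, Appl. Math. Optim. 12 (1984).
\bibitem{Wh} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. 1 (1935).
\end{thebibliography}

\end{document}
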